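\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}{Corollary}
\newcommand\kk{\mathbb{K}}
\newcommand\ok{\mathcal{O}_{\kk}}
\newcommand\zz{\mathbb{Z}}
\newcommand\qq{\mathbb{Q}}
\newcommand\rr{\mathbb{R}}
\newcommand\cc{\mathbb{C}}
\newcommand\ga{\mathfrak{a}}
\newcommand\gc{\mathfrak{c}}
\newcommand\gm{\mathfrak{m}}
\newcommand\abar{\underline{a}}
\newcommand\cG{\mathcal{G}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cM{\mathcal{M}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Li{\mathrm{Li}}
\newcommand\lk{\mathrm{lk}}
\newcommand\Vol{\mathrm{Vol}}
\newcommand\CS{\mathrm{CS}}
\newcommand\eps{\varepsilon}

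\begin{document}

\begin{center}
{\large Multiple elliptic Gamma functions, regulators and Chern--Simons invariants}

\medskip \textit{Number fields with exactly one complex place}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract:}\end{center}
Let $\kk$ be a number field with exactly one complex place. Morain has conjectured that certain values of the multiple elliptic Gamma functions at points of $\kk$ are algebraic units, whose moduli give derivatives of zeta functions at $s=0$. We prove the higher weight counterpart of this statement for the Dedekind zeta function, in every degree $n\geq3$ and every even weight $m$. An explicit polylogarithmic version of Morain's evaluation has real part $\pm\zeta_\kk'(1-m)$, and the complex number itself is, modulo $2i\pi\qq$, the regulator of a generator of $K_{2m-1}(\kk)\otimes\qq$. For $m=2$ this complexifies Borel's volume formula: it expresses the Chern--Simons invariant of an arithmetic hyperbolic $3$-manifold, modulo $\pi^2\qq$, through exponentially convergent series attached to its invariant trace field.

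\tableofcontents

\section{Introduction}

Two facts make the function
$$\theta(z,\tau)=\prod_{k\geq0}(1-q^{k+1}e^{-2i\pi z})(1-q^ke^{2i\pi z}),\qquad q=e^{2i\pi\tau},$$
central in the arithmetic of imaginary quadratic fields. The real part of $\log\theta$ at special points computes derivatives of zeta functions at $s=0$. The imaginary part, which the zeta function does not see, is arithmetic too, since suitable quotients of values of $\theta$ are algebraic. Zagier and Gangl \cite{ZG} predicted a similar phenomenon at negative integers. At $s=-1$, for example, $\log\theta$ is replaced by
\begin{equation}\label{zg}
\sum_{k\geq1}\left(\Li_3(q^k)+2\pi k\,\Im(\tau)\,\Li_2(q^k)\right).
\end{equation}
Up to elementary terms its real part is a partial zeta value, and the resulting complex ``enhanced zeta value'' should be the regulator of an element of $K_3$. This case was recently proved by Sato \cite{Sato}, using complex multiplication.

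Now let $\kk$ be a field of degree $n=r+2\geq3$ with exactly one complex place. Bergeron, Charollois and Garc\'ia \cite{BCG} for $n=3$, and Morain \cite{M1,M2,M3} in general, replace $\theta$ by the multiple elliptic Gamma function $G_{n-2}$ and conjecture that the resulting values are algebraic units. For $n=3$ the limit formula for the modulus is proved in \cite{BCG}, and the independence of the base point in \cite{Gray}. The algebraicity of the analogous numbers for real quadratic fields is a theorem of Radchenko and Wheeler \cite{RW}. Our goal is to prove, in all degrees, that the higher weight versions of Morain's values come from algebraic $K$-theory, imaginary part included.

We first define these values. Fix a complex embedding $w$ of $\kk$ and an orientation of $V=\kk\otimes\rr=\cc\times\rr^r$, so that $\ker w=\rr^r$. A family $\abar=(a_0,\dots,a_r)$ of linearly independent rational linear forms on $\kk$ is \emph{admissible} if the restrictions of the $a_i$ to $\rr^r$ have positive coefficients and any $r$ of these restrictions are independent. Given a lattice $L\subset\kk$, let $\gamma\in L$ be the primitive vector of which $\det(a_0,\dots,a_r,\cdot)$ is a positive multiple, and put $z(v)=w(v)/w(\gamma)$. Choose $\alpha_i\in\kk$ with $a_j(\alpha_i)=\delta_{ij}$. Admissibility implies $z(\alpha_i)\notin\rr$, and we let $d_i$ be the sign of $\Im z(\alpha_i)$. The cones of \cite{M2} are
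$$C^\pm=\{v\in V\mid \forall i,\ a_i(v)\geq0\text{ if }d_i=\pm1,\ a_i(v)<0\text{ if }d_i=\mp1\}.$$
For a polynomial $P$ on $V\otimes\cc$ we set
\begin{equation}\label{defG}
\cG_{\abar}(P,L)=-d_0\cdots d_r\sum_{\pm}(\mp1)^n\!\!\sum_{\lambda\in(L\cap C^\pm)/\zz\gamma}\ \sum_{k\geq0}\frac{(\partial_\gamma^kP)(\lambda-z(\lambda)\gamma)}{(\pm2i\pi)^k}\,\Li_{k+1}\!\left(e^{\pm2i\pi z(\lambda)}\right),
\end{equation}
where $\lambda-z(\lambda)\gamma$ is taken in $V\otimes\cc$. The form $\Im z=\sum_i\Im z(\alpha_i)a_i$ vanishes on $\rr^r$, so the $d_i$ are not all equal. Hence $\pm\Im z>0$ on $C^\pm$, and the series converges exponentially. For $P=1$ it is a logarithm of $G_{n-2,\abar}(0)(0,w)$ in the notation of \cite{M2}. For $n=2$ and $P$ the norm, the same expression leads to \eqref{zg}.

The group $U$ of totally positive units acts freely and cocompactly on $\rr^r_{>0}$. Choose a $U$-invariant triangulation, linear in logarithmic coordinates. Attach to each vertex $b$ a rational linear form $a_b$, so that $a_{ub}(v)=a_b(u^{-1}v)$ and each $r$-simplex carries an admissible family. This is always possible: after a barycentric subdivision the vertices of a simplex lie in distinct orbits, and generic positive forms will do. Let $\Upsilon$ be the list of families carried by representatives of the orbits of $r$-simplices, each ordered according to a fixed orientation of $\rr^r_{>0}$.

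We use the smoothing operation of \cite{CD,M2}. A prime ideal $\gc$ of prime norm $\ell$ is \emph{good} for a fractional ideal $\ga$ if none of the vectors $\gamma\in\ga$ attached to the families in $\Upsilon$ lies in $\gc\ga$. This excludes finitely many $\gc$. Let $\cN$ denote the norm. For $m\geq2$ put $P_\ga=(\cN/\cN(\ga))^{m-1}$ and
\begin{equation}\label{defZ}
\cZ_m(\ga)=\sum_{\abar\in\Upsilon}\left(\ell\,\cG_{\abar}(P_\ga,\gc\ga)-\cG_{\abar}(P_\ga,\ga)\right),\qquad
\cZ_m(\kk)=\frac{2}{\ell^m-1}\sum_{\ga}\cZ_m(\ga).
\end{equation}
In the last sum $\ga$ runs over representatives of the narrow class group, and $\gc$ is good for all of them. Finally, let
$$\hat c_m:K_{2m-1}(\kk)\otimes\qq\longrightarrow\cc/\qq$$
be the regulator defined by $w$ and by the $m$-th Cheeger--Simons class of flat bundles \cite{CS}. For even $m$ its source has dimension one \cite{Bo74}. Here is our main result.

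\begin{theorem}\label{main}
Let $\kk$ be a number field of degree $n\geq3$ with exactly one complex place, and let $m\geq2$ be even. There is a generator $\xi$ of $K_{2m-1}(\kk)\otimes\qq$ such that
$$\cZ_m(\kk)\equiv2i\pi\,\hat c_m(\xi)\pmod{2i\pi\qq}.$$
Moreover $\Re\,\cZ_m(\kk)=\pm\zeta_\kk'(1-m)$.
\end{theorem}

Taking real parts recovers, for these fields, Borel's theorem \cite{Bo77} relating $\zeta'_\kk(1-m)$ to the real regulator. The imaginary part is the new information.

For $m=2$ it has a geometric meaning. The fields with exactly one complex place are the invariant trace fields of arithmetic hyperbolic $3$-manifolds, and Borel \cite{Bo81} expressed the volumes of these manifolds through $\zeta_\kk(2)$. The companion of the volume is the Chern--Simons invariant $\CS(M)\in\rr/\pi^2\zz$, normalised as in \cite{Neu}. It can be computed from a triangulation of $M$, but to our knowledge no counterpart of Borel's formula was available for it.

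\begin{corollary}\label{cor}
Let $M$ be a closed oriented arithmetic hyperbolic $3$-manifold whose invariant trace field $w(\kk)\subset\cc$ has degree at least $3$. Then
$$\Vol(M)+i\,\CS(M)\equiv\Vol(M)\,\frac{\cZ_2(\kk)}{\Re\,\cZ_2(\kk)}\pmod{i\pi^2\qq}.$$
\end{corollary}

All other arithmetic hyperbolic $3$-manifolds have an imaginary quadratic invariant trace field, and then $\CS(M)\in\pi^2\qq$ by \cite{NY}.

We do not prove Morain's conjecture itself, which concerns weight one, and Theorem \ref{main} only applies to the sum over the ideal classes. For a single class we obtain the following limit formula, where $\zeta(\mathfrak b,s)$ is the partial zeta function of the narrow class of $\mathfrak b$.

\begin{theorem}\label{limit}
For every $m\geq2$ and every $\gc$ which is good for $\ga$,
$$2\,\Re\,\cZ_m(\ga)=\pm\left(\ell^m\zeta'((\gc\ga)^{-1},1-m)-\zeta'(\ga^{-1},1-m)\right).$$
\end{theorem}

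Here and below, an unspecified overall sign depends only on $n$, $m$ and the chosen orientations. In particular it is the same for all $\ga$.

To prove Theorem \ref{main} we attach to each $\ga$ a closed solvmanifold $S_\ga$ of dimension $nm-2$, lying in a cusp of $\SL_m(\ok)$, and its image $S_\ga^\vee$ under the inverse transpose. We show that $\cZ_m(\ga)$ is a complex valued linking number on $S_\ga$, and that on a boundary such a linking number is a value of $\hat c_m$. The following relation provides the boundary.

\begin{theorem}\label{relation}
Let $m$ be even and let $\ga$ run over representatives of the class group. In $H_{nm-2}(\SL_m(\ok),\qq)$, the class $\sum_\ga[S_\ga]$ vanishes if $m=2$, and is a linear combination of the $[S_\ga^\vee]$ if $m\geq4$.
\end{theorem}

The method draws on several earlier ideas. Sullivan \cite{Sul} showed that the rational Euler class of a flat $\SL_d(\zz)$-bundle vanishes, and its transgression is the Eisenstein class of Nori and Sczech, see \cite{BKL,BCG20}. Our linking number is a secondary version of this class, which uses the complex place. For totally real fields, the degeneration of Eisenstein classes at the cusps gives rational zeta values \cite{Kings,Blo}; Proposition \ref{cusp} is an analogue with values in $\cc/\qq$. The use of invariant forms in Theorem \ref{relation} is inspired by \cite{Bo77}.

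The paper has four further sections. Section \ref{seclink} constructs the linking number. Section \ref{secformula} evaluates it by the series \eqref{defG} and proves Theorem \ref{limit}. Section \ref{seccusp} contains the proofs of Theorems \ref{relation} and \ref{main}. Section \ref{sechyp} deduces Corollary \ref{cor} and gives an example.

\section{A complex linking number}\label{seclink}

In this section we attach a number in $\cc/\qq$ to certain families of lattices, and we compute it when the family is a boundary.

\subsection{Geometric setup}

Let $S$ be a compact oriented manifold, possibly with boundary, and let $L$ be a local system of lattices of rank $d$ on $S$. We assume that the flat bundle $E=L\otimes\rr$ is a sum $W\oplus W'$ of flat bundles, with $W$ complex of rank $p\geq1$ and $W'$ real and oriented. Put $T=E/L$.

Let $w_1,\dots,w_p$ be local flat coordinates on $W$. A form or current on an open subset of $E$ is \emph{of type $F$} if it is locally divisible by $dw_1\wedge\dots\wedge dw_p$. Such a form restricts to zero on any submanifold along which a non-zero linear combination of the $w_j$ is constant.

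\begin{definition}
An angular form is a closed $(d-1)$-form $\kappa$ of type $F$ on the complement of the zero section of $E$, invariant under positive dilations, with integral $1$ on the unit sphere of each fibre.
\end{definition}

Such a form is $O(|v|^{1-d})$ near the zero section, so it defines a current. Stokes' formula shows that $d\kappa$ is the current $\delta_0$ of the zero section.

Angular forms exist. Choose a hermitian metric on $W$, and for $w\neq0$ let $\eta\in W^\vee$ be the linear form which vanishes on $w^\perp$ and satisfies $\langle\eta,w\rangle=1$. The Bochner--Martinelli form
$$\beta=(2i\pi)^{-p}\,\langle\eta,dw\rangle\wedge\langle d\eta,dw\rangle^{p-1}$$
is of type $F$ and has integral $1$ on spheres. It is closed, being the pull-back of a holomorphic form of top degree on the quadric $\langle\eta,w\rangle=1$. If $\Theta$ is a compactly supported Thom form on $W'$, then
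\begin{equation}\label{kappa}
\kappa=\beta\wedge(w'/|w|)^*\Theta,\qquad(w,w')\in W\oplus W',
\end{equation}
extended by zero where $w=0$, is an angular form.

The form $\beta$ also computes the top Cheeger--Simons class \cite{CS}. On the bundle of quadrics, $W$ splits off a trivial line, so $\hat c_p(W)$ is represented there by a transgression form. This form is holomorphic and $\mathrm{GL}_p(\cc)$-invariant with period $\pm1$, so it is $\pm\beta$. Thus, if $t$ is a nowhere vanishing section of $W$ over a closed oriented manifold $Y$ of dimension $2p-1$,
\begin{equation}\label{chat}
\hat c_p(W)[Y]\equiv\pm\int_Yt^*\beta\pmod\qq.
\end{equation}

The group ring $\qq[L]$ acts by translations on chains, and by pull-back on functions and forms. Let $I$ be its augmentation ideal. A monodromy invariant function $f:L\to\qq$ is \emph{smoothed} if it is a linear combination of products $\chi P$, with $P$ a polynomial and $\chi\neq1$ a character of finite order. Its annihilator $J\subset\qq[L]$ then has finite codimension and satisfies $I+J=\qq[L]$. By a \emph{symbol} we mean a function $g$, smooth outside a compact set, such that $\partial^\alpha g(v)=O(|v|^{a-|\alpha|})$ for some $a$ and all $\alpha$.

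\begin{lemma}\label{sum}
Let $f$ be smoothed, let $g$ be a symbol, and let $\rho$ be a smooth compactly supported function equal to $1$ near $0$. The limit
$${\sum_\lambda}^*f(\lambda)g(\lambda)=\lim_{R\to\infty}\sum_{\lambda\in L}f(\lambda)g(\lambda)\rho(\lambda/R)$$
exists and does not depend on $\rho$. It is smooth (resp.\ holomorphic) in smooth (resp.\ holomorphic) families of symbols.
\end{lemma}

\begin{proof}
Choose $D\in I^k$ with $D\equiv1$ modulo $J$, so that $f=Df$. Summation by parts replaces $g(\lambda)\rho(\lambda/R)$ by a fixed combination of its $k$-th differences. These are $O(|\lambda|^{a-k})$ uniformly in $R$. For large $k$ the limit is therefore an absolutely convergent series which does not involve $\rho$, and the same applies to derivatives in the parameters.
\end{proof}

\subsection{Definition and first properties}

Let $\sigma$ be a smooth section of $W'$. We always assume that $\sigma$ has been multiplied by a sufficiently small $\eps>0$. A \emph{potential} for $(f,\sigma)$ is a current $\psi$ of type $F$ on $E$, smooth outside $L+\sigma$, such that
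\begin{equation}\label{potential}
d\psi=\sum_{\lambda\in L}f(\lambda)\,\delta_{\lambda+\sigma}.
\end{equation}
We also require that $\psi$ be killed by a monodromy stable ideal $J$ of finite codimension with $I+J=\qq[L]$, and that its coefficients be smooth functions on $S$ with values in distributions on the fibres. By Lemma \ref{sum}, an angular form gives a potential
$$\psi_f(v)={\sum_\lambda}^*f(\lambda)\,\kappa(v-\lambda-\sigma).$$

Suppose now that $S$ is closed of dimension $d-2$ and that $\sigma$ vanishes nowhere. Finite rational chains on $E$ modulo $J$ are the chains on $T$ with coefficients in the local system $\cM=\qq[L]/J$. As $I+J=\qq[L]$, the homology of $\cM$ vanishes on each fibre, hence on $T$. The Thom isomorphism for $\sigma\subset T$, which has codimension $d$, now gives two facts. First, $H_{d-2}(T\setminus\sigma,\cM)=0$. Second, $H_{d-1}(T\setminus\sigma,\cM)$ is spanned by small spheres around the points $\lambda+\sigma$, on which $\psi$ has the rational periods $f(\lambda)$. The following definition therefore makes sense.

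\begin{definition}
Let $C$ be a chain on $T\setminus\sigma$, with coefficients in $\cM$, whose boundary is the zero section. We set $\lk(S,\psi)=\int_C\psi\in\cc/\qq$.
\end{definition}

This number is unchanged when $J$ is made smaller, so it is additive in $\psi$.

\begin{lemma}\label{vanishing}
Let $L_1\subset L$ be a sub-local system and put $E_1=L_1\otimes\rr$. Suppose that all characters occurring in $f$ are non-trivial on $L_1$, that $E_1$ projects into a proper complex subspace of $W$, and that $\sigma$ avoids $L+E_1$. Then $\lk(S,\psi_f)=0$.
\end{lemma}

\begin{proof}
The homology of $E_1/L_1$ with coefficients in $\qq[L_1]/(J\cap\qq[L_1])$ vanishes. So $C$ may be taken inside $E_1$, where forms of type $F$ restrict to zero.
\end{proof}

\begin{proposition}\label{boundary}
Suppose that $S=\partial Z$ and that $L$, $W$, $W'$, $f$ and $\sigma$ are defined on the compact oriented manifold $Z$. Assume that $\sigma$ is transverse to the zero section of $W'$, and let $Y$ be its zero locus, a closed oriented manifold of dimension $2p-1$. For the angular form \eqref{kappa} we have
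$$\lk(S,\psi_f)=\pm f(0)\,\hat c_p(W)[Y].$$
\end{proposition}

\begin{proof}
Since $\dim Y<2p$, there is a small section $t$ of $W$ which is zero near $S$ and vanishes nowhere on $Y$. Its graph avoids $L+\sigma$ and bounds the zero section over $S$, so $\lk(S,\psi_f)=\int_Zt^*\psi_f$.

The form $\psi_f(v)-f(0)\kappa(v-\sigma)$ is smooth and closed in a tube around the zero section containing $t$. It vanishes on the zero section, being of type $F$. By Stokes' formula its integral over $t$ is zero. Hence
$$\lk(S,\psi_f)=f(0)\int_{\{t\neq0\}}t^*\beta\wedge(-\sigma/|t|)^*\Theta.$$
As $t$ and $\sigma$ have no common zero, the second factor has compact support in $\{t\neq0\}$. It is Poincar\'e dual to $\pm Y$ there, and we conclude by \eqref{chat}.
\end{proof}

\section{The explicit formula}\label{secformula}

In this section we identify $\cZ_m(\ga)$ with a linking number. Choose logarithms in $V$ of a basis of $U$, and let $A\subset V^\times$ be the exponential of their real span. The group $A$ contains $U$ as a lattice, has norm $1$ and projects isomorphically onto $\rr^r_{>0}$. We transport the triangulation to $A$.

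Let $U'\subset U$ have finite index. We apply section \ref{seclink} with
$$S=U'\backslash A,\quad E=U'\backslash(A\times V),\quad L=\ga,\quad W=\cc,\quad W'=\rr^r,\quad\sigma(b)=\eps\,b\mathbf1,$$
where $\mathbf1=(0;1,\dots,1)\in\cc\times\rr^r$. Put $L'=\gc\ga$ and
$$\phi=\ell\,1_{L'}-1_L=\sum_{\chi_0\neq1}\chi_0,\qquad f_\ga=\phi P_\ga,$$
where $\chi_0$ runs over the characters of $L/L'$. Let $\gm$ be the kernel of the map $\qq[L]\to\cc$ given by any $\chi_0\neq1$. A power of $\gm$ kills $f_\ga$.

\subsection{Evaluation of the linking number}

\begin{proposition}\label{explicit}
Let $J$ be a power of $\gm$. There is a rational chain $C$, bounding the zero section modulo $J$, such that for all small $\eps$ and all potentials $\psi$ for $(f_\ga,\sigma)$ killed by $J$,
$$2i\pi\int_C\psi=\pm[U:U']\,\cZ_m(\ga).$$
\end{proposition}

\begin{proof}
For a simplex $c$ let $V_c\subset V$ be the common kernel of the forms attached to its vertices. It has dimension $r+1-\dim c$. It contains one of the vectors $\gamma$, so every $\chi_0\neq1$ is non-trivial on $L\cap V_c$. We take $\eps$ so small that, for each $r$-simplex $\Delta$ with family $\abar$ and each $b\in\Delta$,
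\begin{equation}\label{small}
0<a_i(\sigma(b))<\min\left(a_i(L)\cap\rr_{>0}\right)\qquad(0\leq i\leq r).
\end{equation}
Then $\psi$ is smooth and closed near $\Delta\times\ker a_i$. We proceed in four steps.

\medskip\noindent\underline{Step 1:} \emph{an algebra of currents.}
For a rational subspace $V'\subset V$, let $\cR(V')$ be the complex of compactly supported currents on $V'$, graded by dimension, modulo $J\cap\qq[L\cap V']$. These are the currents on $V'/(L\cap V')$ with coefficients in a successive extension of the characters $\chi_0\neq1$. Convolution makes $\cR(V')$ a graded commutative differential algebra, whose unit $1$ is the point $0$.

We view currents as distributions with values in multivectors. Call a current \emph{negligible} if its values lie in the exterior algebra of $\ker(w:V'\otimes\cc\to\cc)$. Negligible currents form a differential subalgebra. Their products with simplices of $A$ pair to zero with forms of type $F$.

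On the line $V_\Delta=\rr\gamma$, the rational chain $h_\gamma=([\gamma]-1)^{-1}[0,\gamma]$ satisfies $\partial h_\gamma=1$. If $\dim c=r-1$, then $w$ identifies the plane $V_c$ with $\cc$. Let $y$ span $\ker w$ in $V_c\otimes\cc$, so that $\partial_y$ is a multiple of $\partial/\partial\bar w$. On distributions twisted by $\chi_0$, its Fourier multipliers form a translate of a lattice in $\cc$ which does not contain $0$. So $\partial_y$ is invertible on $\cR(V_c)$. The $1$-current $h_c=-(\partial_y^{-1}1)\,y$ is negligible and satisfies $\partial h_c=1$.

\medskip\noindent\underline{Step 2:} \emph{the chain $C$.}
We look for a $U$-equivariant chain $C=\sum_cC_c\times c$ with $\partial C=\sum_\Delta1\times\Delta$, where $C_c$ is a rational chain of top dimension in $V_c$. Put $C_\Delta=h_\gamma$. For $\dim c<r$, the equation prescribes $\partial C_c$ as a signed sum of the $C_{c'}$, where $c$ is a facet of $c'$. By descending induction this sum is a cycle. It is then a boundary, because the twisted homology of $V_c/(L\cap V_c)$ vanishes. This constructs $C$, which avoids $L+\sigma$ by \eqref{small}.

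\medskip\noindent\underline{Step 3:} \emph{reduction to one simplex.}
Let $\Delta=(b_0,\dots,b_r)$ and let $h_i$ be the current $h_c$ of the facet opposite to $b_i$. Note that $h_j$ is supported in $\ker a_i$ for $j\neq i$. Adjoin to $\cR(V)$ odd variables $e_0,\dots,e_r$ with $\partial e_i=1$. We read $h\,e_{i_0}\cdots e_{i_k}$ as the current $h\times(b_{i_0},\dots,b_{i_k})$, and we discard terms containing no $e_i$. This convention is compatible with $\partial$. Put
$$Z_\Delta=h_\gamma\prod_{i=0}^r(e_i-h_i).$$
Then $\partial Z_\Delta=\prod_i(e_i-h_i)$ is negligible.

Write $C-\sum_\Delta Z_\Delta=\sum_cD_c\times c$. Each $D_c$ has top degree in $\cR(V_c)$, and $D_\Delta=0$. We claim that all $D_c$ are negligible. Indeed, the boundary of the left-hand side is negligible, so by descending induction $\partial D_c$ is negligible. Choose an $(r-1)$-simplex $c'\supset c$. We have $h_{c'}D_c=0$ for degree reasons, so $D_c=h_{c'}\,\partial D_c$, which proves the claim. Therefore
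$$\int_C\psi=\sum_{\Delta\bmod U'}\langle Z_\Delta,\psi\rangle.$$

Now $Z_\Delta=\partial(e_0Z_\Delta)+e_0\,\partial Z_\Delta$, and the last term is negligible. A term of $e_0Z_\Delta$ which contains some $e_i$ with $i\geq1$ does not contain $h_i$. It is thus supported in $\Delta\times\ker a_i$, where $d\psi=0$. The only other term is $\pm h_\gamma h_0\cdots h_r\times\{b_0\}$. The top degree current $h_\gamma h_0\cdots h_r$ is given by a distribution $\pm\Phi$, which we show below to be smooth near $L+\sigma(b_0)$. So Stokes' formula applies, and \eqref{potential} gives
\begin{equation}\label{local}
\langle Z_\Delta,\psi\rangle=\pm\sum_{\lambda\in L}f_\ga(\lambda)\,\Phi(\lambda+\sigma(b_0)).
\end{equation}

\medskip\noindent\underline{Step 4:} \emph{computation of $\Phi$.}
Write $v=x\gamma+\sum_it_i\alpha_i$ and take $y_i=\alpha_i-z(\alpha_i)\gamma$. The choice of $\gamma$ fixes the orientation of the basis $(\gamma,\alpha_0,\dots,\alpha_r)$. So \eqref{local} holds with a sign independent of $\Delta$ if $\Phi$ is the unique solution modulo $J$ of
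\begin{equation}\label{pde}
\partial_\gamma\partial_{y_0}\cdots\partial_{y_r}\Phi=\delta(x)\delta(t_0)\cdots\delta(t_r).
\end{equation}
Let $\chi=\chi_0e^\vartheta$, with $\vartheta$ a small complex linear form on $V$. Giving $\Phi$ modulo $J$ amounts to giving the jets, of a fixed order at $\vartheta=0$, of the quasi-periodic distributions $\sum_\lambda\chi(\lambda)\Phi(v+\lambda)$. We claim that these are the jets of
\begin{equation}\label{series}
\sum_{\lambda\in L/\zz\gamma}\ \sum_j\chi(\lambda)\,\frac{e^{2i\pi jz(v+\lambda)}}{2i\pi j}\prod_{i=0}^rH_{d_i\,\mathrm{sign}(\Re j)}(a_i(v+\lambda)),
\end{equation}
where $j$ runs over the solutions of $e^{-2i\pi j}=\chi(\gamma)$, $H_+=1_{\rr_{>0}}$ and $H_-=-1_{\rr_{<0}}$.

The inner sum is a Fourier series in $x$ with coefficients $O(1/|j|)$, and the choice of signs makes it decay exponentially in $\lambda$. So \eqref{series} converges locally in $L^2$ and is holomorphic in $\vartheta$. Away from the hyperplanes $L+\ker a_i$ it also converges exponentially in $j$, and is smooth. Since $\partial_\gamma z=1$ and $\partial_{y_i}z=0$, the operator in \eqref{pde} sends the term $(\lambda,j)=(0,j)$ to $e^{2i\pi jx}\prod_i\delta(t_i)$. Poisson summation over $j$ proves the claim.

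By \eqref{local}, it remains to evaluate \eqref{series} at $v=\sigma(b_0)$, apply $P_\ga(\partial/\partial\vartheta)$ at $\vartheta=0$ and sum over $\chi_0$. Since $L=L'+\zz\gamma$ we may take $\lambda\in L'$. We have $z(v)=0$ and $2i\pi j=2i\pi j_0-\vartheta(\gamma)$, where $j_0$ runs over $\frac1\ell\zz\setminus\zz$ as $\chi_0$ varies. The factor in front of the product in \eqref{series} becomes
$$e^{2i\pi j_0z(\lambda)}\,\frac{e^{\vartheta(\lambda-z(\lambda)\gamma)}}{2i\pi j_0-\vartheta(\gamma)},\quad\text{which is sent to}\quad e^{2i\pi j_0z(\lambda)}\sum_{k\geq0}\frac{(\partial_\gamma^kP_\ga)(\lambda-z(\lambda)\gamma)}{(2i\pi j_0)^{k+1}}.$$
By \eqref{small}, for $\pm j_0>0$ the product equals $(\pm1)^{n-1}d_0\cdots d_r\,1_{C^\pm}(\lambda)$. Write the sum over $j_0$ as the sum over $\frac1\ell\zz\setminus\{0\}$ minus the sum over $\zz\setminus\{0\}$. The primitive vector attached to $L'$ is $\ell\gamma$, so comparison with \eqref{defG} gives
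$$\sum_{\lambda\in L}f_\ga(\lambda)\,\Phi(\lambda+\sigma(b_0))=\frac{(-1)^{n+1}}{2i\pi}\left(\ell\,\cG_{\abar}(P_\ga,L')-\cG_{\abar}(P_\ga,L)\right).$$
This depends only on the $U$-orbit of $\Delta$. Summing over $\Delta$ completes the proof.
\end{proof}

\subsection{The limit formula}

Proposition \ref{explicit} holds for every potential, so we may choose one adapted to the real part.

\begin{proof}[Proof of Theorem \ref{limit}]
Take $U'=U$, write $v=(w;v_1,\dots,v_r)$ and use the Euclidean norm. Let $q$ be a smooth function equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$, where $\delta>0$ and $4r\delta^2<1$. On $A\times(V\setminus\{0\})$ put
$$q_j=q\left(\frac{(b^{-1}v)_j}{|b^{-1}v|}\right),\qquad\Omega=dq_1\wedge\dots\wedge dq_r,\qquad\kappa=\frac{dw}{2i\pi w}\wedge\Omega.$$
On the support of $\Omega$ we have $w\neq0$ and all $v_j>0$. Up to sign, $\kappa$ is an angular form. Since $|w|^2=\cN(v)/\prod_jv_j$, we have $2i\pi(\kappa-\bar\kappa)=d\log|w|^2\wedge\Omega=d\eta$, with
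$$\eta=\log\cN(v)\,\Omega+\sum_{j=1}^r\pm q_j\,\frac{dv_j}{v_j}\wedge\bigwedge_{k\neq j}dq_k.$$
The form $\eta$ is $U$-invariant and its coefficients are symbols. Put $\tilde\eta(v)=\sum^*f_\ga(\lambda)\eta(v-\lambda-\sigma)$. As $C$ is rational, Proposition \ref{explicit} and Stokes' formula show that $\pm2\,\Re\,\cZ_m(\ga)$ is the integral of $\tilde\eta$ over the zero section.

Because $f_\ga(0)=0$, we may let $\eps$ tend to $0$ in this integral. The terms containing some $dv_j$ then vanish, and we get
$$2\,\Re\,\cZ_m(\ga)=\pm{\sum_{\lambda\neq0}}^*f_\ga(-\lambda)\,\mu(\lambda)\log\cN(\lambda),\qquad\mu(\lambda)=\int_{\mathcal F\times\{\lambda\}}\Omega,$$
where $\mathcal F$ is a compact fundamental domain for $U$ in $A$. The function $\mu$ is smooth and homogeneous of degree $0$, and $\cN$ is positive on its support. By Lemma \ref{sum}, the function $D(s)=\sum^*f_\ga(-\lambda)\mu(\lambda)\cN(\lambda)^{-s}$ is entire, and $2\,\Re\,\cZ_m(\ga)=\pm D'(0)$.

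If $\lambda$ is totally positive, the map $b\mapsto((b^{-1}\lambda)_j/|b^{-1}\lambda|)_j$ is a diffeomorphism from $A$ onto the positive sector of the open unit ball of $\rr^r$. So $\sum_{u\in U}\mu(u\lambda)$ equals a fixed sign for such $\lambda$, and it vanishes for all other $\lambda$. For $\Re s$ large we deduce
$$D(s)=\pm\cN(\ga)^{-s}\left(\ell^{m-s}\zeta((\gc\ga)^{-1},s+1-m)-\zeta(\ga^{-1},s+1-m)\right).$$
The partial zeta functions vanish at $1-m$, because $\kk$ has a complex place. Differentiating at $s=0$ gives the result.
\end{proof}

\section{The cusps of $\SL_m(\ok)$}\label{seccusp}

From now on $m$ is even and $\Gamma=\SL_m(\ok)$. A manifold with a homomorphism from its fundamental group to $\Gamma$ carries a local system $L$ as in section \ref{seclink}, with $d=nm$, $W=\cc^m$ and $W'=\rr^{rm}$. The function
$$f=\ell^m1_{\gc L}-1_L$$
is the sum of the non-trivial characters of $L/\gc L$. It is smoothed, and $f(0)=\ell^m-1$.

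For a fractional ideal $\ga$ put $L_1=\ga^{-1}\oplus\ok^{m-2}$. We identify $\ok^m$ with $L=L_1\oplus\ga$ by an element of $\SL_m(\kk)$. Let the solvable group $Q=V^{m-1}\rtimes A$ act on $V^{m-1}\oplus V$ by
$$(\nu,b)\cdot(v_1,v_2)=\left(b^{-1/(m-1)}v_1+\nu bv_2,\ bv_2\right),$$
the root being taken in $A$. With $U'=\{u^{m-1}\mid u\in U\}$, the lattice $\Lambda_\ga=\ga^{-1}L_1\rtimes U'$ of $Q$ is a subgroup of $\Gamma$. We fix an orientation of $Q$ and define
$$S_\ga=\Lambda_\ga\backslash Q.$$
This is a closed parallelisable manifold of dimension $nm-2$. We write $S_\ga^\vee$ for the same manifold with the inverse transpose homomorphism to $\Gamma$.

\subsection{A relation between the cusps}

\begin{proof}[Proof of Theorem \ref{relation}]
Let $X_k$ be the symmetric space of $\SL_k(V)$. Its points are tuples $(g_0,\dots,g_r)$ of positive definite matrices of determinant $1$, with $g_0$ hermitian and the others real symmetric. On $X_m$ consider the closed invariant form
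$$\omega=\bigwedge_{j=2}^{m-1}\mathrm{Tr}(g_0^{-1}dg_0)^{2j-1}\wedge\bigwedge_{i=1}^r\ \bigwedge_{j=3,5,\dots,m-1}\mathrm{Tr}(g_i^{-1}dg_i)^{2j-1},$$
which is $1$ if $m=2$. As $m-1$ is odd, the algebra of invariant forms on $X_{m-1}$ is the exterior algebra on these factors \cite{Bo74}. So the same formula defines a volume form on $X_{m-1}$, and $\omega$ has degree $\dim X_{m-1}=\dim X_m-(nm-1)$.

On block diagonal matrices, each factor of $\omega$ is the sum of the corresponding forms of the blocks. It is unchanged when a block is multiplied by a positive function, because $\mathrm{Tr}(g^{-1}dg)^{2j-2}=0$ for $j\geq2$. So the restriction of $\omega$ to matrices with blocks of sizes $k$ and $m-k$ is pulled back from $X_k\times X_{m-k}$.

We claim that $\omega$ extends smoothly to the Borel--Serre bordification $\overline X_m$ \cite{BS}. This space is covered by the corners of the minimal rational parabolic subgroups. Let $t_1,\dots,t_{m-1}\geq0$ be the boundary coordinates of such a corner, given by the inverses of the simple roots. The Iwasawa decomposition provides a coframe in which $\omega$ has constant coefficients. It consists of the $dt_k/t_k$ and of smooth forms multiplied by monomials in the $t_k$. The variable $t_k$ divides such a monomial exactly for the directions in the unipotent radical of the $k$-th maximal parabolic subgroup. The terms of $\omega$ involving none of these directions make up the restriction to block diagonal matrices, and so do not contain $dt_k/t_k$. This proves the claim. It also shows that on a face of type $k$ the form $\omega$ is pulled back from $X_k\times X_{m-k}$. For $1<k<m-1$ this space has smaller dimension than $X_{m-1}$, so $\omega$ vanishes on the face.

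Represent a class in $H^{nm-2}(\Gamma,\cc)$ by a closed $\Gamma$-invariant form $\alpha$ on $\overline X_m$. By Stokes' formula on the compact orbifold $\Gamma\backslash\overline X_m$, the integrals of $\alpha\wedge\omega$ over the faces add up to zero. Only the stabilisers of hyperplanes and of lines contribute.

By Steinitz's theorem, the $\Gamma$-orbits of hyperplanes are represented by the decompositions $L_1\oplus\ga$, one for each ideal class. In the stabiliser of such a hyperplane, the subgroup $\Lambda_\ga\rtimes\SL(L_1)$ has index $[\ok^\times:U']$. The quotient of the face by this subgroup fibres over $\SL(L_1)\backslash X_{m-1}$ with fibre $S_\ga$. The face therefore contributes
$$\pm\frac{\langle\alpha,[S_\ga]\rangle}{[\ok^\times:U']}\int_{\SL(L_1)\backslash X_{m-1}}\omega.$$
The sign does not depend on $\ga$, since $\SL_m(\kk)$ preserves $\omega$ and the orientation. The last integral is non-zero, and it does not depend on $\ga$ either. Indeed, by strong approximation it is inversely proportional to the Haar measure of $\SL(L_1\otimes\widehat\zz)$, and these groups are conjugate under the adelic group $\mathrm{GL}_{m-1}$.

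If $m=2$ there are no other faces. If $m\geq4$, applying the inverse transpose shows that the stabilisers of lines contribute fixed multiples of the $\langle\alpha,[S_\ga^\vee]\rangle$. Since $\alpha$ is arbitrary, the relation holds over $\cc$, and hence over $\qq$.
\end{proof}

\subsection{The linking numbers of the cusps}

On $S_\ga$ and $S_\ga^\vee$ we use sections of the form $\sigma(g)=\eps\,g\cdot\sigma_0$, for $g\in Q$. We take $\sigma_0=(0,\dots,0,\mathbf1)$ on $S_\ga$ and $\sigma_0=(\mathbf1,\dots,\mathbf1)$ on $S_\ga^\vee$.

\begin{proposition}\label{cusp}
Suppose that $\gc$ is good for $\ga$. For any angular form and small $\eps$,
$$\lk(S_\ga,\psi_f)=\pm(m-1)^r\,\frac{\cZ_m(\ga)}{2i\pi}\quad\text{in }\cc/\qq.$$
If $m\geq4$, then $\lk(S_\ga^\vee,\psi_f)=0$.
\end{proposition}

\begin{proof}
On $S_\ga^\vee$, every coordinate subspace containing the last axis is flat. For $m\geq4$, those with indices $\{1,m\}$ and $\{2,\dots,m\}$ are proper, and their lattices generate $L$. Split $f$ into the sum of the characters which are non-trivial on the first lattice and the sum of the others, which are non-trivial on the second. Both parts are rational and invariant, and Lemma \ref{vanishing} applies to each. This proves the second assertion.

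On $S_\ga$, the same lemma removes the characters which are non-trivial on $L_1$. The remaining ones add up to $\phi(\lambda_2)$, with $\phi$ as in section \ref{secformula}. Let $\psi$ be the corresponding potential. It is $L_1$-invariant and killed by $\gm$.

Put $y=v_1-\nu v_2$ and let $T_2=U'\backslash(A\times V/\ga)$ be the torus bundle of section \ref{secformula}, with its section $\sigma_2=\eps b\mathbf1$. The projection $\pi:T\to T_2$ is a flat bundle whose fibre, in the coordinates $(\nu,y)$, is the torus
$$\mathbb T=(V^{m-1}/\ga^{-1}L_1)\times(V^{m-1}/L_1).$$
Its monodromy is linear, and $\lambda\in\ga$ acts unipotently by $(\nu,y)\mapsto(\nu,y-\nu\lambda)$. Let $\mathrm{vol}_y$ be the invariant volume form of mass $1$ on the second factor. It is Poincar\'e dual to $\mathbb T_0=\{y=0\}$. We define a current on $A\times V$ by
$$\psi_2=\int_{\mathbb T}\psi\wedge\mathrm{vol}_y.$$
It is $U'$-invariant, of type $F$, smooth outside $\ga+\sigma_2$, and it depends smoothly on $b$. It is killed by a power $J$ of $\gm$, since $\ga$ acts unipotently on $\mathrm{vol}_y$.

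Over the point $\lambda+\sigma_2$, the support of $d\psi$ is the graph $\{y=-\nu\lambda\}$, with multiplicity $\phi(\lambda)$. The integral of $\mathrm{vol}_y$ over this graph is the degree of $\nu\mapsto-\nu\lambda$, which is $\pm(\cN(\lambda)/\cN(\ga))^{m-1}$. Therefore $\pm\psi_2$ is a potential for $(f_\ga,\sigma_2)$. As $[U:U']=(m-1)^r$, Proposition \ref{explicit} gives a chain $C$ with
$$2i\pi\int_C\psi_2=\pm(m-1)^r\cZ_m(\ga).$$

It remains to lift $C$ to $T$. Put $e=n(m-1)$ and $\cM=\qq[\ga]/\gm$. For $J$ small enough, $1\mapsto1\otimes[\mathbb T_0]$ defines a map of local systems $\qq[\ga]/J\to\cM\otimes H_e(\mathbb T,\qq)$. It sends $C$ to a class in
$$H_{n-1}\left(T_2\setminus\sigma_2,\,0\,;\,\cM\otimes H_e(\mathbb T,\qq)\right).$$
Multiplication by $2$ on the fibres of $\pi$ acts by $2^j$ on $H_j(\mathbb T,\qq)$, and so splits the Leray spectral sequence over $\qq$ (Lieberman's trick). The group above is thus the $2^e$-eigenspace in
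$$H_{nm-1}\left(T\setminus\pi^{-1}(\sigma_2),\,\pi^{-1}(0)\,;\,\cM\right).$$
The boundary of our class is, up to sign, the class of $\{v_2=0,\ y=0\}$, which is the zero section over $S_\ga$. We may therefore represent it, up to sign, by a rational chain $\widehat C$ bounding that section.

The form $\psi$ is closed on $T\setminus\pi^{-1}(\sigma_2)$ and vanishes on $\pi^{-1}(0)$, so it defines a relative class. This class is unchanged by averaging over the translations of $\mathbb T$. On averaged forms, the decomposition into eigenspaces is the decomposition by degree along the fibres. Hence $\int_{\widehat C}\psi$ is obtained by integrating the averaged form over $\mathbb T_0$, which gives $\pm\psi_2$, and then over $C$. So $\lk(S_\ga,\psi)=\pm\int_C\psi_2$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Sum Theorem \ref{limit} over the narrow class group. Multiplication by $\gc$ permutes the classes, so $\Re\,\cZ_m(\kk)=\pm\zeta_\kk'(1-m)$. This is non-zero, since for even $m$ the function $\zeta_\kk$ has a simple zero at $1-m$.

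A system of representatives for the narrow class group is a disjoint union of systems of representatives for the class group. By Theorem \ref{relation} there are integers $k>0$ and $k_\ga$, with $k_\ga=0$ if $m=2$, such that
$$S=k\sum_\ga S_\ga+\sum_\ga k_\ga S_\ga^\vee$$
vanishes in $H_{nm-2}(\Gamma,\qq)$. These manifolds are parallelisable, and rational framed bordism coincides with rational homology. So after multiplying $k$ and the $k_\ga$ by a positive integer, $S$ bounds a compact oriented manifold $Z$ over which the map to $B\Gamma$ extends.

Extend $\sigma$ to a section of $W'$ over $Z$ which is transverse to zero, and let $Y$ be its zero locus. Propositions \ref{boundary} and \ref{cusp} give
$$k(m-1)^r\sum_\ga\frac{\cZ_m(\ga)}{2i\pi}\equiv\pm(\ell^m-1)\,\hat c_m(W)[Y]\pmod\qq.$$
Thus $\cZ_m(\kk)/2i\pi$ is the value of $\hat c_m$ on a class in $H_{2m-1}(\SL(\kk),\qq)$.

By the Milnor--Moore theorem, this group is the direct sum of $K_{2m-1}(\kk)\otimes\qq$ and of the decomposable classes. The class $\hat c_m$ vanishes on the latter. Indeed, for flat bundles the mixed terms of the Whitney formula \cite{CS} are cup products with Chern classes, which are rationally zero. This gives $\xi$. It is non-zero because $\Re\,\cZ_m(\kk)\neq0$, so it is a generator.
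\end{proof}

\section{Hyperbolic interpretation}\label{sechyp}

We finally translate the case $m=2$ into hyperbolic geometry. Let $M$ be a closed oriented hyperbolic $3$-manifold and let $W_M$ be the flat bundle given by a lift of its holonomy to $\SL_2(\cc)$. By \cite{Yos}, in the normalisation of \cite{Neu},
\begin{equation}\label{yoshida}
i\left(\Vol(M)+i\,\CS(M)\right)\equiv\pm4\pi^2\,\hat c_2(W_M)[M]\pmod{\pi^2\qq}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor}]
Both sides of the formula are multiplied by the degree in a finite cover. We may therefore assume that $\pi_1(M)$ lies in the norm one group of a quaternion algebra over $\kk$ \cite{MR}. Left multiplication on this algebra gives a homomorphism $\pi_1(M)\to\SL_4(\kk)$, whose flat bundle under $w$ is $W_M\oplus W_M$. So $\hat c_2(W_M)[M]$ is a rational multiple of $\hat c_2(\xi)$. By Theorem \ref{main} and \eqref{yoshida}, there is $q\in\qq$ with
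$$\Vol(M)+i\,\CS(M)\equiv q\pi\,\cZ_2(\kk)\pmod{i\pi^2\qq}.$$
Taking real parts determines $q$.
\end{proof}

\noindent\textbf{Example:} Let $\kk=\qq(x)$ with $x^3=x+1$. The narrow class number is $1$ and $U=x^\zz$. We may take for $\Upsilon$ the single family $\abar=(a_0,a_1)$, where $a_0$ and $a_1$ are the coefficients of $x^2$ and $x$ in the basis $(1,x,x^2)$. Then $\gamma=\pm1$, and the ideal $\gc=(x-2)$ of norm $5$ is good for $\ok$. The Weeks manifold $M$ has invariant trace field $\kk$ and volume $3\cdot23^{3/2}\zeta_\kk(2)/(4\pi^4)=12\pi|\zeta_\kk'(-1)|$, see \cite{MR}. For the orientation corresponding to $w$, Corollary \ref{cor} becomes
$$\Vol(M)+i\,\CS(M)\equiv\pm\pi\left(5\,\cG_{\abar}(\cN,\gc)-\cG_{\abar}(\cN,\ok)\right)\pmod{i\pi^2\qq}.$$
As a numerical check, for $\Im w(x)>0$ the first terms of \eqref{defG} give
$$\frac{5\,\cG_{\abar}(\cN,\gc)-\cG_{\abar}(\cN,\ok)}{2i\pi}\approx\pm\left(\frac95+0.060+0.048\,i\right),$$
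while the known invariants of $M$ are $|\CS(M)|/2\pi^2\approx0.060$ and $\Vol(M)/2\pi^2\approx0.048$.

\medskip
By analogy with \cite{ZG} and \cite{M3}, one expects each $\cZ_m(\ga)$ to be the regulator of an element of $K_{2m-1}\otimes\qq$ of the narrow Hilbert class field. Our argument does not reach this refinement, because Theorem \ref{relation} only concerns the sum of the cusps.

\end{document}
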